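\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\RG}{R\Gamma}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
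\DeclareMathOperator{\tr}{tr}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\eop}{\hfill\rule{6pt}{6pt}\medskip}

\title{Integral homology of torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the Khovanov homology of every torus knot, with integer coefficients. To coprime integers $p<q$ we attach a module over a polynomial ring. It is spanned by products of minors of Toeplitz matrices, whose sizes are read off from Euclid's algorithm for $(p,q)$. We prove that its Koszul complex is homotopy equivalent to the Khovanov complex of the negative $(p,q)$-torus knot. We also identify the integral homology of the $(n,kn)$-torus links with the cohomology of a Koszul complex on a tower of projective lines.
\end{abstract}

\section{Introduction}

Khovanov homology \cite{Kh} is a bigraded abelian group attached to a link, with the Jones polynomial as its Euler characteristic. It can be computed from any diagram, but it is known for few infinite families of non-alternating knots. Torus knots are the standard test case. Their Jones polynomials are very simple, while their homology is thick and has torsion of high order.

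The homology of $T_{2,q}$ was found in \cite{Kh}, and the rational homology of $T_{3,q}$ by Sto\v si\'c \cite{St2} and Turner \cite{Tu}. For more strands, Sto\v si\'c showed that the homology of $T_{p,q}$ stabilizes as $q\to\infty$ \cite{St1}, and he found the last non-zero group of $T_{2k,2kn}$ \cite{St2}. Ren \cite{Ren} determined the Lee filtration of all torus links. Smaller complexes for torus links are constructed in \cite{Ke} and \cite{CGLS}. The triply graded homology of torus links is known \cite{Me,HM}, and in characteristic zero there are conjectures that derive Khovanov homology from it by means of Cherednik algebras \cite{GORS} or Hilbert schemes \cite{GNR}. Gorsky, Oblomkov and Rasmussen \cite{GOR} conjectured that the stable homology is the Koszul homology of the coefficients of $(x_0+x_1y+x_2y^2+\cdots)^2$. Ballinger, Gorsky, Hogancamp and Wang \cite{BGHW} constructed a rational spectral sequence that starts from this Koszul complex. They also point out that no explicit prediction had been made for general $(p,q)$.

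In this paper we describe the integral homology of $T_{p,q}$ for all coprime $p$ and $q$. The answer is an explicit subcomplex of the Koszul complex of \cite{GOR}. Each step of Euclid's algorithm for $(p,q)$ multiplies the underlying module by the minors of a Toeplitz matrix in the variables $x_j$. We also treat the links $T_{n,kn}$. We do not treat torus links with $1<\gcd(p,q)<\min(p,q)$, and we do not extract a closed formula for the ranks of the groups.

The proof starts from the construction of Khovanov homology by Cautis and Kamnitzer \cite{CK}, which uses sheaves on varieties of lattices. We carry it out over $\Z$ and add a potential. The potential deforms the homology over a polynomial ring, and it turns the full twist into a line bundle. The deformed homology of a torus knot is then the space of sections of a line bundle, and we compute it by a sequence of crossing changes.

Several ideas come from earlier work. The correspondence between Jucys--Murphy braids and line bundles, and between Coxeter braids and flag Hilbert schemes, is due in the triply graded setting to Gorsky, Negu\c t and Rasmussen \cite{GNR} and to Oblomkov and Rozansky \cite{OR1,OR2}. The matrix coordinates in Proposition \ref{koszul} are close to those of \cite{OR1}. Moving a line across lattice points is the method of \cite{Me}, and the knots that arise are among the monotone knots of \cite{GL}. Products over Euclid's algorithm appear in the inductive filtration of \cite{GORS} and, for semigroups of plane curves, in \cite{BoN}.

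Section \ref{not} fixes notation, and Section \ref{main} states the theorems. In Section \ref{lat} we compute the cohomology of some line bundles, and in Section \ref{def} we construct the deformation. The theorems are proved in Section \ref{proofs}. Section \ref{ex} contains two examples.

\section{Notation}\label{not}

We write $\cH^{i,j}(K)$ for the integral Khovanov homology of $K$, in homological degree $i$ and quantum degree $j$. The unknot has homology in bidegrees $(0,\pm1)$. The torus link $T_{p,q}$ is positive, and $\overline T_{p,q}$ is its mirror image. Their Khovanov complexes are dual to each other. A bigraded module is \emph{even} if it vanishes in odd homological degrees.

Fix an integer $r\ge1$, and put
\[
R=\Z[x_0,\dots,x_{r-1}],\qquad f_j=\sum_{i=0}^jx_ix_{j-i}\quad(0\le j<r),\qquad B=\Z[f_0,\dots,f_{r-1}],\qquad A=B[x_0].
\]
The bidegrees are $\deg x_j=(-2j,-2j-2)$ and $\deg f_j=(-2j,-2j-4)$. After inverting $2x_0$ one can solve successively for $x_1,x_2,\dots$ in terms of $x_0$ and the $f_j$. Hence $B$ is a polynomial ring, and $1,x_0$ is a basis of the fraction field of $R$ over that of $B$. The non-trivial automorphism of this extension changes the sign of every $x_j$. For $1\le n\le r$, the ring $R_n=B[x_0,\dots,x_{n-1}]$ is the polynomial ring on $x_0,\dots,x_{n-1},f_n,\dots,f_{r-1}$.

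For $0\le n\le r$, let $\cM_n\subset R$ be the additive group spanned by the minors of all sizes, including the empty minor $1$, of the $n\times n$ matrix
\[
\begin{pmatrix}
x_0&0&\cdots&0\\
x_1&x_0&\cdots&0\\
\vdots&\vdots&\ddots&\vdots\\
x_{n-1}&x_{n-2}&\cdots&x_0
\end{pmatrix}.
\]
Given two coprime positive integers, record the smaller one and subtract it from the larger one. Repeat until one of them equals $1$. The recorded numbers $m_1\ge\dots\ge m_s\ge2$ are the \emph{multiplicities} of the pair. For example, $(5,7)$ has multiplicities $5,2,2$.

Let $\tau_i=\sigma_i^{-1}$ be the negative generators of the braid group on $n$ strands. Put $J_1=1$ and $J_{i+1}=\tau_iJ_i\tau_i$, so that $J_1\cdots J_n$ is the negative full twist. For a sequence $b=(b_1,\dots,b_{n-1})$ with $0=b_0\le b_1\le\dots\le b_{n-1}$, put
\[
\beta_b=\tau_{n-1}\cdots\tau_1\,J_1^{a_1}\cdots J_n^{a_n},\qquad a_1=0,\quad a_{n-j}=b_{j+1}-b_j\quad(0\le j\le n-2).
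\]
Its closure $K_b$ is a knot in the solid torus, and hence in $S^3$. The braid $\beta_b$ has $n-1+2|b|$ crossings, where $|b|=\sum b_j$. Adding $k$ negative full twists replaces $b$ by the sequence $b^{(k)}$ with entries $b_j+kj$.

We call $b$ \emph{linear} if $b_j=\lfloor\kappa j+c\rfloor$, where $\kappa$ is irrational, $|c|<\min(\kappa,1)$, and $\kappa j+c\notin\Z$ for $0\le j\le n$. If $b$ is linear, so is $b^{(k)}$ for $k\ge0$.

\section{The homology of torus knots}\label{main}

Let $2\le p<q$ be coprime, with multiplicities $m_1,\dots,m_s$, and take $r=p$. Define the $B$-module
\[
M_{p,q}=A\cdot\cM_{m_1}\cM_{m_2}\cdots\cM_{m_s}\subset\Z[x_0,\dots,x_{p-1}].
\]
Let $\xi_0,\dots,\xi_{p-1}$ be odd variables with $\deg\xi_j=(-2j-1,-2j-4)$.

\begin{theorem}\label{t1}
The integral Khovanov complex of $\overline T_{p,q}$ is homotopy equivalent to the Koszul complex
\[
M_{p,q}\otimes\Lambda[\xi_0,\dots,\xi_{p-1}],\qquad d\xi_j=f_j,
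\]
with the quantum degree shifted by $1-(p-1)(q-1)$. Thus
\[
\cH^{i,j}(\overline T_{p,q})\cong\bigoplus_{l\ge0}\Tor^B_l(M_{p,q},\Z)^{\,i+l,\ j+(p-1)(q-1)-1}.
\]
\end{theorem}

The graded dual of this complex computes the homology of $T_{p,q}$. Tensoring with a field gives the following.

\begin{corollary}
Over any field $\mathbb F$, the Khovanov homology of $\overline T_{p,q}$ is the table of graded Betti numbers of $M_{p,q}\otimes\mathbb F$ over $\mathbb F[f_0,\dots,f_{p-1}]$.
\end{corollary}

The multiplicity $p$ occurs $\lfloor q/p\rfloor$ times, and $\cM_p$ contains $1,x_0,\dots,x_{p-1}$. So in any fixed quantum degree, $M_{p,q}$ is the whole polynomial ring when $q$ is large. The limit $q\to\infty$ of Theorem \ref{t1} is therefore the conjecture of \cite{GOR}, in the integral form stated in \cite{BGHW}.

For links we need the tower of projective lines $Y_n$ and the line bundle $\cD_n$ defined in the next section. The group $GL_2$ acts on $Y_n$. Let $v$ be the vector field of the nilpotent matrix $e_1\mapsto e_2\mapsto0$.

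\begin{theorem}\label{t2}
For $n\ge1$ and $k\ge0$, the integral Khovanov homology of $\overline T_{n,kn}$ is, up to a shift, the hypercohomology of the complex
\[
\big(\Omega^n_{Y_n/\Z}\xrightarrow{\ \iota_v\ }\cdots\xrightarrow{\ \iota_v\ }\Omega^1_{Y_n/\Z}\xrightarrow{\ \iota_v\ }\cO_{Y_n}\big)\otimes\cD_n^{\,k}.
\]
\end{theorem}

\section{Line bundles on varieties of lattices}\label{lat}

Let $L_0=\Z[y]e_1\oplus\Z[y]e_2$. Let $Y_n$ be the scheme over $\Z$ of chains $L_0\supset L_1\supset\dots\supset L_n$ such that $yL_{i-1}\subset L_i$ and $\cL_i=L_{i-1}/L_i$ is a line bundle. The bidegrees $\deg y=(2,2)$, $\deg e_1=(0,0)$ and $\deg e_2=(0,-2)$ define an action of a two-dimensional torus. All our sheaves are equivariant. Until the gradings are fixed after Proposition \ref{kh}, isomorphisms are homogeneous but may shift the bidegree.

The scheme $Y_{i+1}$ is the projectivization of $\cE_i=L_i/yL_i$, and $\det\cE_i$ is trivial. The map $y:\cL_i\to\cL_{i+1}$ vanishes on the divisor $D_i=\{L_{i+1}=yL_{i-1}\}$, so $\cO(D_i)=\cL_{i+1}\cL_i^{-1}$. There is a $\PP^1$-bundle
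\[
\pi:D_i\to Y_{n-2},\qquad L_\bullet\mapsto(L_0,\dots,L_{i-1},y^{-1}L_{i+2},\dots,y^{-1}L_n),
\]
with $\cL_i=\cO(1)$ and $\cL_{i+1}=\cO(-1)$. For $a\in\Z^n$ write $\cL^a=\bigotimes\cL_i^{a_i}$, and let $\hat a$ be $a$ with $a_i$ and $a_{i+1}$ deleted. We have an exact sequence
\begin{equation}\label{res}
0\to\cL^{(\dots,a_i+1,\,a_{i+1}-1,\dots)}\to\cL^a\to\cO_{D_i}(a_i-a_{i+1})\otimes\pi^*\cL^{\hat a}\to0 .
\end{equation}
In particular, exchanging two adjacent entries that differ by one does not change $\RG(Y_n,\cL^a)$. Also, $\RG(Y_n,\cL^a)=0$ if $a_n=-1$. Part (a) of the next lemma is a known property of these varieties, cf.\ \cite{FF}.

\begin{lemma}\label{van}
{\rm(a)} If $a_1\ge\dots\ge a_n\ge0$, then $\cL^a$ has no higher cohomology, and $H^0(\cL^a)$ is free of rank $\prod(a_i+1)$.

{\rm(b)} If all entries of $a$ lie in $\{-1,0,1\}$, and $k$ of them equal $-1$, then $H^j(\cL^a)=0$ for $j>k$.
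\end{lemma}

\pf (a) We use induction on $n$ and on $a_2+\dots+a_n$. The case $n\le1$ is clear. Apply (\ref{res}) with $i=1$, where $D_1=\PP^1\times Y_{n-2}$. In the subsheaf, move the entry $a_2-1$ to the right past all entries equal to $a_2$. The result either ends with $-1$, or is covered by the induction hypothesis. The ranks add up correctly because $(a_1+2)a_2+(a_1-a_2+1)=(a_1+1)(a_2+1)$.

(b) If $k=0$, sort the entries and use (a). Otherwise move the last $-1$ to the right past zeros. If it reaches the end, all cohomology vanishes. If it meets a $1$, apply (\ref{res}) to this pair. The subsheaf has $k-1$ entries equal to $-1$. The quotient pushes forward to $\cL^{\hat a}[-1]$, and $\hat a$ also has $k-1$ such entries. \eop

Put $\cD_n=\det(L_0/L_n)=\cL_1\cdots\cL_n$. It is generated by the \emph{Pl\"ucker sections} $u_1\wedge\dots\wedge u_n$, with $u_i\in L_0$. Let $\Omega_n\subset Y_n$ be the open set where $e=e_1\wedge ye_1\wedge\dots\wedge y^{n-1}e_1$ is non-zero. Its complement is the union of the $D_i$ and the divisor $\{e_1\in L_1\}$. On $\Omega_n$ we have
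\[
L_i=\langle\, y^ie_1,\ e_2-x(y)e_1\rangle,\qquad x(y)=x_0+x_1y+\dots+x_{n-1}y^{n-1},
\]
so $\Omega_n=\Spec\Z[x_0,\dots,x_{n-1}]$, with the bidegrees of Section \ref{not}. We trivialize $\cL_i$ on $\Omega_n$ by $y^{i-1}e_1$.

\begin{lemma}\label{minors}
The group $H^0(Y_n,\cD_n)$ is spanned by Pl\"ucker sections, and restriction to $\Omega_n$ identifies it with $\cM_n$. Restriction to $D_i$ gives a surjection $\cM_n\to H^0(Y_{n-2},\cD_{n-2})=\cM_{n-2}$.
\end{lemma}

\pf Up to sign, the wedge products of vectors $y^ie_1$ and $y^je_2$ restrict to the minors of the Toeplitz matrix. Consider the $2^n$ minors formed from the first $k$ columns and any $k$ rows, for $0\le k\le n$. Their diagonal monomials are distinct. As in the Jacobi--Trudi formula, they are unitriangular with respect to these monomials in the dominance order. So they are linearly independent modulo every prime, and by Lemma \ref{van}(a) they form a basis. Finally, $e_1\wedge e_2\wedge yu_1\wedge\dots\wedge yu_{n-2}$ restricts on $D_i$ to $u_1\wedge\dots\wedge u_{n-2}$. \eop

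\section{A deformation of Khovanov homology}\label{def}

Let $U_{2k}\subset Y_{2k}$ be the open set where $L_0$ is the direct sum of $L_{2k}$ and the vectors of degree less than $k$ in $y$. There $L_{2k}=y^kgL_0$ for a unique matrix $g=1+g_1y^{-1}+g_2y^{-2}+\cdots$. The \emph{core} $\{g=1\}$ is the Springer fibre of type $(k,k)$, and has dimension $k$. Define a $B[y]$-linear operator $\Phi$ and a function $W$ on $U_{2k}\times\Spec B$ by
\[
\Phi e_1=e_2,\qquad \Phi e_2=\Big(\sum_{j<r}f_jy^j\Big)e_1,\qquad W=\text{coefficient of $y^{-1}$ in }\tr(\Phi g).
\]
The function $W$ has bidegree $(2,0)$ and vanishes on the core.

Let $\cC_{2k}$ be the derived category of bigraded matrix factorizations of $W$. Its objects are equivariant coherent sheaves with an endomorphism of bidegree $(1,0)$ whose square is $W$. Thus $\cC_0$ consists of bigraded dg $B$-modules. We use pull-back, proper push-forward and tensor product of factorizations, with the usual adjunctions, projection formula and base change; see \cite{EP,BFK}. All functors are given by kernels, and all natural transformations by maps of kernels, so cones are defined. We also use three standard facts.
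\begin{itemize}
\item A locally contractible object is zero.
\item Every object is locally contractible near a point where $dW\ne0$, the differential being taken relative to $B$.
\item Suppose that $s$ is a regular section of a bundle $\cN$, and that $W=v(s)$ for some $v:\cN\to\cO$. Then the structure sheaf of $\{s=0\}$ is isomorphic to the Koszul factorization $(\Lambda^\bullet\cN^\vee,\ \iota_s+v\wedge)$.
\end{itemize}

The map $\pi$ preserves $g$. Writing $\iota$ for the inclusion of $D_i\cap U_{2k}$, we may therefore define the cup and the cap as in \cite{CK}:
\[
G_i=\iota_*(\cL_{i+1}\otimes\pi^*-):\cC_{2k-2}\to\cC_{2k},\qquad F_i=\pi_*(\cL_{i+1}\otimes\iota^*-):\cC_{2k}\to\cC_{2k-2}.
\]
Both $\cO(D_i)|_{D_i}$ and $\omega_\pi$ equal $\cL_{i+1}^2$. Hence $G_i$ has left adjoint $F_i[1]$ and right adjoint $F_i[-1]$, and the unit fits into a triangle
\begin{equation}\label{circle}
\id\to F_iG_i[-1]\to\id[-2].
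\end{equation}

Let $\Gamma_i\subset U_{2k}\times U_{2k}$ consist of the pairs of chains that agree except possibly at $L_i$. It is a divisor in the $\PP^1$-bundle $\PP(L_{i-1}/L_{i+1})$ over either factor. Its two components are the diagonal and $E=D_i\times_\pi D_i$, and they meet along the diagonal of $E$. Let the positive crossing $T_i^+$ have kernel $\cO_{\Gamma_i}$, and let the negative crossing $T_i^-$ be its right adjoint.

The kernel of $G_iF_i$ is $\cO_E(-1,-1)$, the ideal of the diagonal of $E$. The Koszul resolution of that diagonal gives the first of the triangles
\begin{equation}\label{skein}
T_i^+\to\id\to G_iF_i[1],\qquad G_iF_i[-1]\to\id\to T_i^-,
\end{equation}
and the second is adjoint to it. The maps between $\id$ and $G_iF_i[\pm1]$ are the unit and the counit. By the adjunction formula, the dualizing sheaf of $\Gamma_i$ over one factor is $\cL_{i+1}\boxtimes\cL_i^{-1}$. If $X_i$ denotes tensoring with $\cL_i$, this gives
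\begin{equation}\label{affine}
T_i^-\cong X_{i+1}T_i^+X_i^{-1}.
\end{equation}

A tangle diagram in Morse position now defines a functor. For a link diagram $D$, let $C(D)\in\cC_0$ be the value of this functor on $B$. The next proposition is the invariance theorem of \cite{CK} in our setting. The argument follows \cite{An}.

\begin{proposition}\label{inv}
Up to isomorphism and shift, the functor of a diagram depends only on the isotopy class of the unoriented tangle.
\end{proposition}

\pf Distant cups, caps and crossings commute by base change. The divisors $D_i$ and $D_{i+1}$ meet transversally, and both projections map their intersection isomorphically to $Y_{2k-2}$. Since $\cL_{i+1}\cL_{i+2}$ is trivial there, we get $F_iG_{i+1}\cong\id\cong F_{i+1}G_i$.

The first Reidemeister move, $T_i^\pm G_i\cong G_i[\pm1]$, follows from (\ref{circle}) and (\ref{skein}). For the second move we use the following criterion \cite{Ad,AL,Mea}. Suppose that the cone $Q$ of the unit $\id\to G^RG$ is an equivalence, and that $G^R\cong QG^L$. Then the cone of the counit $GG^R\to\id$ is an equivalence. The criterion applies to $G_i$ by (\ref{circle}), so $T_i^+$ and $T_i^-$ are mutually inverse.

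For $j=i\pm1$, both $T_i^-G_j$ and $T_j^+G_i$ are cones of maps $G_i[-1]\to G_j$. By the two adjunctions, each of these maps freely generates the module of all such maps over $\End(\id)$. So they differ by a unit, and $T_i^-G_j\cong T_j^+G_i$. This is the pitchfork move. It gives $T_i^-T_{i+1}^-G_i\cong G_{i+1}$. Hence $T_i^-T_{i+1}^-$ conjugates $T_i^-$ to $T_{i+1}^-$, which is the third move. The moves involving caps follow by adjunction. \eop

By (\ref{circle}) and (\ref{skein}), $C(D)$ is a perfect $B$-module. Put $B_0=B/(f_1,\dots,f_{r-1})=\Z[f_0]$.

\begin{proposition}\label{kh}
There is an integer $c\ne0$ such that $C(D)\otimes^L_BB_0$ is, up to a shift, the complex of the cube of resolutions of $D$ for the Frobenius algebra $B_0[X]/(X^2-cf_0)$. In particular, $C(D)\otimes_B^L\Z$ is the integral Khovanov complex of $D$.
\end{proposition}

\pf We work over $B_0$, where $W=\tr(\Phi g_1)$.

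\emph{Dots.} Deform $U_{2k}$ over the affine space with coordinates $y_1,\dots,y_{2k}$, by requiring $(y-y_i)L_{i-1}\subset L_i$. The formulas for $g$ and $W$ extend to this family. Let $j$ be the inclusion of $U_{2k}$ into the subfamily over the $i$-th coordinate line. The triangle $j^*j_*\to\id\to\id[2]$ defines an endomorphism $z_i$ of the identity functor, of bidegree $(2,0)-\deg y=(0,-2)$. Any other line through the origin gives the corresponding linear combination of the $z_i$. A functor that extends over such lines intertwines the corresponding operators.

The kernel $\Gamma_i$ extends to the family, with $y_i$ and $y_{i+1}$ exchanged, and so do the line bundles. The cup and the cap extend over $y_i=y_{i+1}$, with $L_{i+1}=(y-y_i)L_{i-1}$. Indeed, $g$ is then multiplied by $1-y_i/y$, which does not change $W$ because $\tr\Phi=0$. So $z_i+z_{i+1}$ vanishes on $G_i$ and on $F_i$, and all other dots slide along strands.

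Consequently each component of a link carries a dot, which acts on homology and is well defined up to sign. The isomorphisms of Proposition \ref{inv} respect the dots, since a dot can be placed away from a local move. On a circle of a crossingless diagram, the operator $(-1)^iz_i$ does not depend on the point chosen. We denote it by $X$.

\emph{One circle.} By (\ref{circle}), the module $V=\Hom(G_1B_0,G_1B_0)$ is free of rank two, on generators of bidegrees $(0,0)$ and $(0,-2)$. The cone of $z_1$ on $V$ is, up to a shift, the endomorphism complex of $j_*G_1B_0$. The family over the $y_1$-line consists of a line $\ell\subset\Z^2$ and a matrix $\eta$ with $\eta\ell=0$. It is the total space of $\cO(-1)^2$ over $\PP^1$, and $W=-\tr(\Phi\eta)$ is linear on its fibres. So the cone is the cohomology on $\PP^1$ of a Koszul complex $\Lambda^\bullet(\cO(-1)^2)$. This has dimension at most two over any field, and it vanishes where $\Phi$ is invertible. Therefore $z_1$ is non-zero on $V/f_0V$ modulo every prime, and it is invertible when $f_0$ is. This gives $V\cong B_0[X]/(X^2-cf_0)$ with $c\ne0$.

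\emph{The cube.} By Proposition \ref{inv}, the homology of a crossingless diagram is a tensor power of $V$, with the dots acting on the factors. It lies in a single homological degree. Consider an edge of the cube given by (\ref{skein}), between resolutions with $l$ and $l-1$ circles. The edge map commutes with the dots. Its cone belongs to a diagram with one crossing, which is an unlink of $l-1$ components. So the edge map has maximal rank over every field in which $f_0=0$.

It follows that a merge is surjective, and sends $1$ to $\pm1$. For a split, the image of $1$ is killed by the difference $X'-X''$ of the two new dots, so it is a multiple of $X'+X''$. By injectivity and homogeneity it equals $\pm(X'+X'')$. Thus all edge maps are the standard ones up to sign. In particular they are non-zero, so the spectral sequence of the cube has a single row, and the total complex is equivalent to that row. The composition of two standard edge maps is non-zero. Hence our signs differ from the standard ones by a cocycle on the cube, and they can be removed by changing the signs of the generators. \eop

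From now on we shift $C(D)$ so that Proposition \ref{kh} holds with the usual gradings. The isomorphisms of Proposition \ref{inv} then have bidegree zero, because they do so after tensoring with $\Z$. We write $C(K)$ for the resulting invariant, and $H(K)$ for its homology, which is a bigraded $B$-module.

\begin{lemma}\label{change}
Let $K^+$ and $K^-$ be knots whose diagrams differ in one crossing, positive and negative respectively. Let $K^\infty$ be the knot obtained from the unoriented resolution. Suppose that $H(K^+)$ and $H(K^\infty)$ are even, and that $H(K^\infty)$ is torsion-free over $B$. Then there is an exact sequence
\[
0\to H(K^+)\xrightarrow{\ \rho\ }H(K^-)\to N\to0,
\]
where $\rho$ has bidegree $(0,-2)$, and $N$ is a quotient of $H(K^\infty)$, shifted by an even homological degree. In particular $H(K^-)$ is even.
\end{lemma}

\pf Let $\rho$ be induced by $T_i^+\to\id\to T_i^-$. By (\ref{skein}), its cone is the cone of a map $\varphi$ between two shifted copies of $C(K^\infty)$. Let $\lambda$ be the linking number of the oriented resolution. The diagram of $K^\infty$ has $2\lambda$ more negative crossings than that resolution. So in the cone, the source and the target of $\varphi$ are shifted in homological degree by $2\lambda-1$ and $2\lambda$.

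At the point $f_0=1$, $f_j=0$ $(j>0)$, over $\mathbb C$, we obtain Lee's homology \cite{Lee}. There $\rho$ is an isomorphism, since it matches the canonical generators. The cone is perfect, so it is also acyclic over the fraction field of $B$. As $H(K^\infty)$ is torsion-free, $\varphi$ is injective on homology. The homology of the cone is then the even module $N=\operatorname{coker}\varphi$, and the long exact sequence breaks up as stated. \eop

The following property is the reason for introducing the potential. A \emph{tangle object} is the image of $B\in\cC_0$ under the functor of a tangle.

\begin{proposition}\label{jm}
On tangle objects, $X_i$ is isomorphic to the functor of the braid $J_i$. In particular, tensoring with $\cD_n$ adds a negative full twist on the first $n$ strands.
\end{proposition}

\pf By (\ref{affine}) we have $X_{i+1}\cong T_i^-X_iT_i^-$. So it suffices to show that $e_1:\cO\to\cL_1$ becomes an isomorphism after tensoring with a tangle object. All our kernels preserve $g$, so tangle objects are supported on the core. It is therefore enough to check that $dW\neq0$ at the points of the core where $e_1\in L_1$.

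At such a point $L_1=\langle e_1,ye_2\rangle$. This lattice is preserved by the map $\gamma_t$ given by $e_1\mapsto e_1$ and $e_2\mapsto e_2+ty^{-1}e_1$. Applying $\gamma_t$ to $L_1,\dots,L_{2k}$ gives a curve in $U_{2k}$. On this curve $g=\gamma_t$, and hence $W=t$. \eop

\section{Proofs}\label{proofs}

Throughout this section $n\le r$. Let $\fc\in\cC_{2n}$ be the object of $n$ nested cups. Its support is
\[
\Sigma_0=\{L_{2n-i}=y^{n-i}L_i\text{ for }0\le i\le n\}\cong Y_n,
\]
and $\fc=\cO_{\Sigma_0}\otimes\cD_n^{-1}$. By adjunction, the closure of a braid $\beta$ on the first $n$ strands has complex $\Hom(\fc,\beta\fc)$, up to a shift.

\begin{proposition}\label{koszul}
There are a bundle $\cN$ of rank $n$ on $Y_n$ and a map $v:\cN\to\cO$ on $Y_n\times\Spec B$ whose Koszul complex $\cK=(\Lambda^\bullet\cN,\iota_v)$ has the following properties.

{\rm(a)} Up to a shift, $\Hom(\fc,T^-_{n-1}\cdots T_1^-(\cL^a\otimes\fc))\cong\RG(\cK\otimes\cL^a)$, compatibly with multiplication by sections of line bundles. Here the cohomological degree on the right is added to the homological degree.

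{\rm(b)} The zero scheme of $v$ consists of the chains such that $\Phi$ preserves every $L_i$ and acts by the same scalar on all the $\cL_i$.

{\rm(c)} The bundle $\cN^\vee$ is filtered by $\cL_1^2$ and the bundles $\cL_i\cL_{i+1}$, for $1\le i<n$. Here $\cL_1^2$ is a quotient, and the image of $v$ in it is the vector field of $\Phi$ on $Y_1=\PP^1$.
\end{proposition}

\pf We first introduce coordinates on $U_{2n}$. Put $M=y^{-n}L_n$. The lattices $y^{-i}L_i$ and $y^{-n}L_{2n-i}$, for $0\le i\le n$, form two increasing chains that end at $M$. They start at $L_0$ and at $gL_0$. Both of these are complementary to $P=y^{-1}\Z[y^{-1}]^2$. So the bundle $V=M\cap P$ is identified with $M/L_0$ and with $M/gL_0$. In this way $V$ gets two flags $F,F'$ and two actions $\eta,\eta'$ of $y$, with
\[
\eta F_i\subset F_{i-1},\qquad\eta'F'_i\subset F'_{i-1},\qquad F_i/F_{i-1}=\cL_i^{-1}.
\]
Define $I:\cO^2\to V$ by $I=g-1$. For $u\in V$, let $Ju$ and $wu$ be the coefficients of $y^{-1}$ in $u$ and in $\Phi u$. Then
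\[
\eta-\eta'=IJ,\qquad W=\tr(wI),\qquad\Sigma_0=\{I=0,\ F=F'\}.
\]
At every point, the maps $J\eta^j$ have no common kernel, because they give the coefficients of $u$.

The object $T_1^+\cdots T_{n-1}^+\cO_{\Sigma_0}$ is the push-forward of a Koszul complex on a tower of $n-1$ projective lines over $\Sigma_0$, with one equation for each step. The zero scheme of these equations maps isomorphically to
\[
\Sigma=\{I=0,\ F_i'\subset F_{i+1}\text{ for all }i\}.
\]
Indeed, the intermediate flags are $(F_1',\dots,F_i',F_{i+1},\dots,F_n)$, and $\eta$ acts on $F_{i+1}/F_i'$ by $\tr\eta|_{F_{i+1}}-\tr\eta|_{F_i'}=0$. Since $\Sigma$ lies in the core, its dimension is at most $n$. So the equations form a regular sequence, and the object is $\cO_\Sigma$. The bundle $\cD_n$ commutes with these crossings. Hence the left side of (a) is $\Hom(\cO_\Sigma,\cO_{\Sigma_0}\otimes\cL^a)$.

Next we present $\Sigma$ as the zero scheme of a section. Inside $\fg=\End V$, let $\fh$, $\fb$ and $\fn$ be the subbundles of maps that send every $F_i'$ into $F_{i+1}$, $F_i$ and $F_{i-1}$ respectively. Define
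\[
\delta:\Hom(\cO^2,V)\oplus\fg/\fh\to\fg/\fb\oplus\cO,\qquad\delta(I_1,h)=\big(\eta h-h\eta'-I_1J,\ \tr(I_1J)\big).
\]
This is well defined, since $\eta\fh$ and $\fh\eta'$ lie in $\fb$. Along $\Sigma_0$, the dual map is
\begin{equation}\label{dual}
\fn\oplus\cO\to\Hom(V,\cO^2)\oplus\fh^\perp,\qquad(\xi,z)\mapsto\big(J(z-\xi),\ [\xi,\eta]\big).
\end{equation}
It is injective on fibres. For if the image of $(\xi,z)$ is zero, then $J\eta^j(z-\xi)=0$ for all $j$, so $\xi=z$, and both vanish.

Thus $\cN=\ker\delta$ is a bundle of rank $n$ on an invariant neighbourhood of $\Sigma_0$. It has the section $s=(I,\id)$, because $\tr(IJ)=\tr\eta-\tr\eta'=0$. The zero scheme of $s$ is $\Sigma$, so $s$ is regular. Moreover $W=v(s)$, where $v(I_1,h)=\tr(wI_1)$. We may therefore replace $\cO_\Sigma$ by its Koszul factorization near $\Sigma_0$. As $s$ vanishes on $\Sigma_0$, only the differential $\iota_v$ remains. This proves (a).

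By (\ref{dual}), $v$ vanishes exactly where $w=J(z-\xi)$ for some $\xi\in\fn$ that commutes with $\eta$. This says that $\Phi$ preserves $M$ and acts on $M/L_0$ as $z-\xi$. Equivalently, $\Phi$ preserves each $L_i$ and acts by $z$ on each $L_i/yL_{i-1}$. Since $\Phi$ has trace zero on $\cE_{i-1}$, it then acts by $-z$ on each $\cL_i$. This proves (b).

Restriction of maps to $F_{n-1}$ is a surjection from the complex (\ref{dual}) onto the same complex for $n-1$, compatible with $v$. Its kernel is
\[
\Hom\big(V/F_{n-1},\ [\,F_{n-1}\xrightarrow{(J,\eta)}\cO^2\oplus F_{n-2}\,]\big).
\]
By taking determinants, we see that this complex resolves $\cL_n\cL_{n-1}$. For $n=1$ the bundle $\cN^\vee$ is the tangent bundle $\cL_1^2$ of $\PP^1$, and $v$ is the vector field of $\Phi$. This proves (c). \eop

\noindent\textbf{Proof of Theorem \ref{t2}:} By Proposition \ref{jm}, the complex of $\overline T_{n,kn}$ is $\Hom(\fc,\cD_n^k\otimes\fc)$. Repeat the preceding proof with $\Sigma_0$ in place of $\Sigma$, using the map
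\[
\Hom(\cO^2,V)\oplus\fg/\fb\to\fg/\fn,\qquad(I_1,h)\mapsto\eta h-h\eta'-I_1J.
\]
Now $\cN^\vee$ is the cokernel of the infinitesimal action $\fb\to\Hom(V,\cO^2)\oplus\fn$ on pairs $(J,\eta)$. This is the tangent bundle of $Y_n$. When all $f_j$ are zero, $v=(\Phi J,0)$ is the vector field of $\Phi$. The theorem follows from Proposition \ref{kh}. \eop

We return to the knots $K_b$. By Propositions \ref{jm} and \ref{koszul}, up to a shift,
\[
C(K_b)\cong\RG(\cK\otimes\cL^a),\qquad C(K_{b^{(k)}})\cong\RG(\cK\otimes\cL^a\otimes\cD_n^k).
\]
On $\Omega_n$, the zero scheme of $v$ is given by $x(y)^2\equiv\sum f_jy^j$ modulo $y^n$. So it is $\Spec R_n$, and $\cK$ is a resolution of $R_n$ there. The zero scheme misses $\{e_1\in L_1\}$. It meets $D_i$ only where $2f_0=0$, since there $\Phi$ acts on $\cE_{i-1}$ with two equal eigenvalues, with trace zero and with determinant $-f_0$. Hence the restriction map
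\begin{equation}\label{restr}
H(K_b)\to R_n
\end{equation}
becomes an isomorphism when $2f_0$ is inverted. It kills the groups $H^j(\cK\otimes\cL^a)$ with $j\neq0$.

The next lemma provides the induction.

\begin{lemma}\label{lines}
{\rm(a)} If $n$ and $m$ are coprime and positive, then $b_j=\lfloor jm/n\rfloor$ is linear, and $K_b=\overline T_{n,m}$.

{\rm(b)} Let $b$ be linear, on $n$ strands. One can pass from the zero sequence to $b$, and from $b$ to any $b^{(k)}$, through linear sequences, by steps of the following kind. Each step increases one entry by one, and changes a positive crossing of the knot into a negative one. The unoriented resolution of that crossing is isotopic in the solid torus either to a trivial circle, or to $K_{b'}$ for a linear sequence $b'$ on fewer than $n$ strands.
\end{lemma}

\pf Use a longitudinal coordinate $s\in\mathbb R/\Z$ on the solid torus, and polar coordinates with angle $\theta\in\mathbb R/\Z$ on the meridian discs. Orient it so that increasing $\theta$ along $s$ produces negative crossings. For irrational $\kappa$, let $\gamma$ be the embedded line $s=t$, $\theta=\kappa t+c$ on the torus of radius $1/2$. Close up the arc $\gamma[0,n]$ inside the disc $s=0$ as follows. Go radially from $\gamma(n)$ to the centre, then along the ray $\theta=0$ to the boundary, then along the boundary to $\theta=c$, and finally go radially to $\gamma(0)$. Call this knot $K(n,\kappa,c)$.

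Since $\gamma$ is embedded in the torus, we may let its radius decrease with $t$. Then slide each point $\gamma(j)$ backwards along its circle until it is next to the ray $\theta=0$. The piece $\gamma[j,j+1]$ becomes the $(n-j)$-th strand from the centre. It winds $b_{j+1}-b_j$ times around the inner strands, where $b_j=\lfloor\kappa j+c\rfloor$ for $j\ge1$ and $b_0=0$. The closing arc contributes $\tau_{n-1}\cdots\tau_1$. So $K(n,\kappa,c)=K_b$. If $\kappa$ is close to $m/n$ and $c$ is close to $0$, then the closing arc can be replaced by a short arc on the torus. This proves (a).

For (b), perturb the parameters so that $1,\kappa,c$ are linearly independent over $\Q$. Follow the path $(t\kappa,tc)$ for $0<t\le1$, or the path $(\kappa+t,c)$ for $0\le t\le k$. Along these paths the entries of $b$ increase one at a time, and at each such moment the slope is irrational. When $b_j$ increases, $\gamma(j)$ passes through the ray $\theta=0$. The exponent sum of the braid drops by two, so a positive crossing becomes negative.

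Now let $(\kappa,c)$ be the parameters at that moment. The unoriented resolution joins $\gamma[0,j]$ to the inner half of the ray, and the outer half of the ray to $\gamma[j,n]$. The part of the resulting knot outside radius $1/2$ is a single arc, with feet at $\gamma(0)$ and $\gamma(j)$. Slide this arc in the direction of $\gamma$, so that its feet move to $\gamma(t)$ and $\gamma(j+t)$, until $t=\min(j,n-j)$. Nothing is in its way, and both pieces of $\gamma$ get shorter. Up to a rotation, the result is $K(2j-n,\kappa,c)$ if $2j>n$, and $K(n-2j,\kappa,-c)$ if $2j<n$. If $2j=n$, it is a circle in a meridian disc. \eop

\begin{proposition}\label{free}
If $b$ is linear, then $H(K_b)$ is even and torsion-free over $B$. Consequently {\rm(\ref{restr})} is injective, and $C(K_b)$ is quasi-isomorphic, as a dg $B$-module, to its image $M_b\subset R_n$, up to a shift.
\end{proposition}

\pf We use induction on $n$. The homology of the unknot is even and free. So Lemmas \ref{change} and \ref{lines} show that $H(K_b)$ is even, and they give injective $B$-linear maps
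\[
\rho_k:H(K_b)\to H(K_{b^{(k)}}).
\]
The knot $K_b$ is the closure of a negative braid. Its Khovanov complex lies in quantum degrees at most $1-2|b|$, and $\cH^{0,1-2|b|}(K_b)\neq0$ by \cite{Ra}. As $B$ is generated in negative quantum degrees, $1-2|b|$ is also the top quantum degree of $H(K_b)$. Shift each of these modules so that its top quantum degree is zero. Every crossing change has quantum degree $-2$ and increases $|b|$ by one, so $\rho_k$ now has quantum degree zero.

Grade $\RG(\cK\otimes\cL^a\otimes\cD_n^k)$ so that its restriction to $\Omega_n$ has degree zero. We claim that for any fixed $Q$, this restriction is an isomorphism in quantum degrees $\ge-Q$ when $k$ is large. Let $\partial$ be the divisor of the section $e$. The cone of the restriction is filtered by the complexes
\[
\RG(\partial,\Lambda^j\cN\otimes\cL^a\otimes\cD_n^l)\otimes B,\qquad l>k.
\]
On the proper scheme $\partial$, the bundle $\cD_n$ is generated by the non-constant minors, all of which have quantum degree at most $-2$. The sum over $l\ge0$ of the cohomology groups on $\partial$ is therefore a finitely generated module over the polynomial ring on these minors. So the $l$-th term lies in quantum degrees at most $\mathrm{const}-2l$. This proves the claim.

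For large $k$, the claim shows in particular that the top quantum degree of $H(K_{b^{(k)}})$ is that of $1\in R_n$. So the two normalizations of the quantum degree agree. Let $z\in H(K_b)$ be homogeneous and non-zero. For large $k$, the element $\rho_k(z)$ has non-zero image in the domain $R_n$. Hence $z$ is not a torsion element.

The kernel of (\ref{restr}) is torsion, so it is zero. In particular $H^j(\cK\otimes\cL^a)=0$ for $j\ne0$. The complex $\RG(\cK\otimes\cL^a)$ of bigraded $B$-modules thus has a single cohomology module, and is quasi-isomorphic to it. \eop

It remains to find $M_b$. For an $(n,n)$-tangle $\tau$, let $C_k(\tau)$ be the complex of its closure, with $\cD_n^k$ inserted just above $\tau$. By Proposition \ref{jm}, this insertion adds $k$ negative full twists. Every element of $\cM_n$ gives a map $C_0(\tau)\to C_1(\tau)$. We call $\tau$ \emph{generated} if the images of these maps span the homology of $C_1(\tau)$.

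\begin{lemma}\label{annular}
Whether $\tau$ is generated depends only on the isotopy class of its closure in the solid torus.
\end{lemma}

\pf Isotopies of $\tau$ commute with multiplication by sections. It remains to compare $\tau'\tau''$ with $\tau''\tau'$, where $\tau'$ is a crossing, a cup or a cap. The Pl\"ucker sections depend only on the lattice that lies between the left and the right strands of the closure. Tangles on the right strands do not change this lattice, and neither do crossings on the left strands. So they commute with the determinant bundle and with its sections. For a cup or a cap on the left strands the same holds, with the sections matched by the surjection of Lemma \ref{minors}.

Now move $\tau'$ up past $\cD^k$, around the caps, down the right strands past $\cD^k$, and around the cups. This gives isomorphisms $C_k(\tau'\tau'')\cong C_k(\tau''\tau')$ for $k=0,1$, under which the two sets of multiplication maps correspond. \eop

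\begin{proposition}\label{gen}
For the zero sequence, $M_0=A$. For every linear $b$ on $n$ strands, $M_{b^{(1)}}=\cM_n\cdot M_b$.
\end{proposition}

\pf First let $b=0$. The vector field of $\Phi$ on $\PP^1\times\Spec B$ has zero scheme $\{x_0^2=f_0\}=\Spec A$. Over it, $\cL_1$ is trivial, and $L_1$ has the basis $ye_1$, $e_2-x_0e_1$. So the part of $Y_n\times\Spec B$ above it is $Y'\cong Y_{n-1}\times\Spec A$. By Proposition \ref{koszul}(c), $\cK$ is quasi-isomorphic to a Koszul complex on $Y'$. Its term in degree $-j$ is filtered by the line bundles
\[
\cN_S=\bigotimes_{i\in S}\cL_i^{-1}\cL_{i+1}^{-1},\qquad S\subset\{1,\dots,n-1\},\quad|S|=j.
\]
Let $S$ be non-empty. The last non-zero exponent of $\cN_S$ is $-1$. Moving it to the end shows that $\cN_S$ has no cohomology. Hence $M_0=H^0(Y',\cO)=A$.

The exponents of $\cN_S\otimes\cD_n$ lie in $\{-1,0,1\}$. The exponent of $\cL_i$ is $-1$ only if both $i-1$ and $i$ lie in $S$, which happens at most $|S|-1$ times. By Lemma \ref{van}(b), $H^{|S|}(Y',\cN_S\otimes\cD_n)=0$. Therefore $H^0(Y',\cD_n)$ surjects onto $H^0(\cK\otimes\cD_n)$. By Lemma \ref{minors} for $Y_{n-1}$, the former is spanned over $A$ by the Pl\"ucker sections of $\det(L_1/L_n)$. After wedging with $e_1$, these are $A$-linear combinations of elements of $\cM_n$. So $M_{0^{(1)}}=\cM_n\cdot A$, and $\beta_0$ is generated.

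For general $b$ we show that $\beta_b$ is generated, by induction on $n$ and on the steps of Lemma \ref{lines}(b). Consider one step, from $K^+$ to $K^-$, and write the two knots as closures of tangles that differ in one crossing. By Proposition \ref{free}, Lemma \ref{change} applies both to these knots and to the knots with one more full twist. We obtain two short exact sequences, and multiplication by $\cM_n$ maps the first to the second. The submodule of the second sequence is spanned by these products, because $K^+$ is generated. So is its quotient, because $K^\infty$ is generated by Lemma \ref{annular} and the induction on $n$. (A trivial circle is generated, since $\cD_0=\cO$.) Hence $K^-$ is generated. \eop

\noindent\textbf{Proof of Theorem \ref{t1}:} We first take $r\ge q$. For coprime positive $n,m\le r$, let $M(n,m)\subset R$ be the module $M_b$ of the sequence $b_j=\lfloor jm/n\rfloor$ on $n$ strands. By Proposition \ref{gen},
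\begin{equation}\label{euclid}
M(n,1)=M(1,m)=A,\qquad M(n,m)=\cM_n\cdot M(n,m-n)\quad\text{for }m>n.
\end{equation}

The knots $\overline T_{n,m}$ and $\overline T_{m,n}$ are isotopic, so there is a homogeneous $B$-linear isomorphism $M(n,m)\to M(m,n)$. Both modules contain $1$ and $x_0$, because the trivializing section of $\cL^a$ on $\Omega_n$ extends to $Y_n$ when $b$ is non-negative and non-decreasing. These two elements span the parts of $R$ of quantum degree $0$ and $-2$, and $R$ has nothing in higher quantum degree. So the isomorphism sends $1$ to $\pm1$ and $x_0$ to $\pm x_0$. As $1,x_0$ is a basis over the fraction field of $B$, the isomorphism is, up to sign, either the identity or the automorphism $x_j\mapsto-x_j$.

A product of $A$ with groups $\cM_i$ is invariant under this automorphism. So (\ref{euclid}) and induction along Euclid's algorithm give
\[
M(p,q)=A\cdot\cM_{m_1}\cdots\cM_{m_s}\subset R_p .
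\]
Since $R_p=\Z[x_0,\dots,x_{p-1}][f_p,\dots,f_{r-1}]$, this module is $M_{p,q}[f_p,\dots,f_{r-1}]$.

By Propositions \ref{kh} and \ref{free}, the Khovanov complex of $\overline T_{p,q}$ is quasi-isomorphic to $M(p,q)\otimes_B^L\Z$, up to a shift. This is the Koszul complex of $f_0,\dots,f_{p-1}$ on $M_{p,q}$. Both complexes are free and finitely generated in each quantum degree, so they are homotopy equivalent. Finally, the element $1$ spans the top quantum degree of the Koszul complex. It must therefore lie in bidegree $(0,1-2|b|)=(0,1-(p-1)(q-1))$. \eop

\section{Homology of the $(2,3)$- and $(4,5)$-torus knots}\label{ex}

For the trefoil, $f_0=x_0^2$, $f_1=2x_0x_1$ and $M_{2,3}=A+Ax_1$. As a $B$-module, $M_{2,3}$ has the generators $1$, $x_0$, $x_1$, $x_0x_1$ and the two independent relations
\[
f_1\cdot1=2\cdot(x_0x_1),\qquad f_1\cdot x_0=2f_0\cdot x_1 .
\]
So $\Tor_0=\Z^3\oplus\Z/2$, and $\Tor_1=\Z$ comes from the second relation. Theorem \ref{t1} gives $\Z$ in bidegrees $(0,-1)$, $(0,-3)$, $(-2,-5)$ and $(-3,-9)$, and $\Z/2$ in bidegree $(-2,-7)$. This is the homology of the negative trefoil.

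For $\overline T_{4,5}$ we have $M_{4,5}=A\cdot\cM_4$. In bidegree $(-8,-14)$ the polynomial ring has the basis
\[
\alpha=x_0x_1x_3,\qquad\beta=x_0x_2^2,\qquad\gamma=x_1^2x_2 .
\]
In this bidegree, $(f_0,\dots,f_3)M_{4,5}$ is spanned by
\[
f_1x_3=2\alpha,\qquad f_2x_2=2\beta+\gamma,\qquad f_3x_1=2\alpha+2\gamma .
\]
The module $M_{4,5}$ has one further generator, $x_0(x_2^2-x_1x_3)=\beta-\alpha$, and it has order four modulo these three elements. Hence $\cH^{-8,-25}(\overline T_{4,5})$ has a summand $\Z/4$. By duality, this is the $\Z/4$ in $\cH^{9,25}(T_{4,5})$ that is known from computer calculations.

\end{document}
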